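\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\IB}{\mathbb{B}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\AND}{\textup{\texttt{and}}}
\newcommand{\OR}{\textup{\texttt{or}}}
\newcommand{\NOT}{\textup{\texttt{not}}}
\newcommand{\XOR}{\textup{\texttt{xor}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\diff}{\mathrm{d}}

\title{On the monotone depth of weighted threshold functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

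\begin{document}
\maketitle

\begin{abstract}
Majority has been known since the 1980s to have monotone circuits of logarithmic
depth. Whether this extends to votes with arbitrary nonnegative weights has
remained open. Our main result is that it does: every weighted threshold function
of $n$ variables has a monotone circuit of fan-in two and depth $O(\log n)$, and
hence a monotone formula of polynomial size. The previous bounds, due to Beimel
and Weinreb, were $O(\log^2 n)$ and $n^{O(\log n)}$. It follows that every weighted
threshold access structure has a perfect secret sharing scheme with shares of
polynomial size, however large the weights are.

The proof uses an integer derivative that resembles the hazard derivative of Ikenmeyer et al. Two
players search the derivative of a sequence of carries for its most significant
nonzero entry, sending only ten bits per round. A chain rule then lets them check
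all rounds at once.

We also obtain hazard-free circuits of logarithmic depth for adding many binary
numbers.
\end{abstract}

{\footnotesize\noindent\textbf{2012 ACM Computing Classification System:}
Theory of computation -- Circuit complexity; Communication complexity;
Cryptographic primitives}

\section{Introduction}

This paper is about evaluating a weighted vote without negations. Write
$\IB=\{0,1\}$. We call $f\colon\IB^n\to\IB$ a \emph{weighted threshold function}
if there are real numbers $w_1,\dots,w_n\ge0$ and $\theta$ such that
\[
  f(x)=1 \iff \sum_{i=1}^n w_ix_i\ge\theta .
\]
These functions appear as gates of threshold circuits \cite{GHR92,GK98}, as access
structures in secret sharing \cite{Sha79,BTW08}, and as the carry signals of adders.
We phrase everything in terms of circuits.

Our circuits consist of $\AND$- and $\OR$-gates of fan-in two, $\NOT$-gates, and
constants. A circuit without $\NOT$-gates is \emph{monotone}, and $D_+(f)$ is the
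least depth of a monotone circuit for $f$. A circuit of depth $d$ unfolds into a
formula with at most $2^d$ leaves, so logarithmic depth implies polynomial formula
size.

\subsection{Addition and Hazards}

If all weights equal $1$, then $D_+(f)=O(\log n)$ by the work of Ajtai, Koml\'os and
Szemer\'edi \cite{AKS83} or of Valiant \cite{Val84}. Polynomially bounded integer
weights are handled by repeating variables. In general, however, the weights need
$\Theta(n\log n)$ bits \cite{Mur71,Has94}. Long weights are harmless when negations
are available, because a carry-save adder sums them in depth $O(\log n)$. But the
binary digits of a sum are not monotone functions of the summands.

The obstacle can be expressed in three-valued logic. Add an \emph{unstable} value
$\mfu$, order the values as $0<\mfu<1$, let $\AND$ and $\OR$ be minimum and maximum,
and put $\NOT\,\mfu=\mfu$. The \emph{resolutions} of a ternary string are the Boolean
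strings that agree with it wherever it is not $\mfu$.

\begin{definition}[Hazard]
A ternary input is a \emph{hazard} of a circuit if the output on it is $\mfu$ although
the output is the same on all of its resolutions. A circuit is \emph{hazard-free} if
none of its outputs has a hazard.
\end{definition}

Even the smallest adder causes a hazard. To test $x_1+x_2\ge1$, one may compute the
two digits of the sum and output $(x_1\ \XOR\ x_2)\ \OR\ (x_1\ \AND\ x_2)$. On the input
$(1,\mfu)$ both digits are unstable, and so is the output, yet both resolutions are
accepted. Ikenmeyer, Komarath, Lenzen, Lysikov, Mokhov and Sreenivasaiah showed that,
for monotone functions, avoiding hazards is exactly as hard as avoiding negations.

\begin{theorem}[\cite{IKL19}]\label{thm:ikl}
Every monotone circuit is hazard-free. Conversely, a hazard-free circuit for a
nonconstant monotone function can be made monotone by replacing each gate with at
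most one monotone gate. Neither size nor depth increases.
\end{theorem}

For weighted threshold functions, the best circuits we know of are those of Beimel
and Weinreb.

\begin{theorem}[\cite{BW06}]
Every weighted threshold function has a monotone circuit of polynomial size and
depth $O(\log^2 n)$.
\end{theorem}

The resulting formulas and information-theoretic secret sharing schemes have size
$n^{O(\log n)}$. This leaves the following question.
\begin{center}
Can a weighted vote be evaluated in logarithmic depth without negations?
\end{center}

\subsection{Our Contribution}

\paragraph*{Logarithmic depth.}
We answer the question affirmatively.

\begin{theorem}\label{thm:main}
Every weighted threshold function $f$ of $n\ge2$ variables satisfies
$D_+(f)=O(\log n)$. In particular, $f$ has a monotone formula of size $n^{O(1)}$.
The constants do not depend on the weights.
\end{theorem}

The depth is optimal up to a constant factor whenever $f$ depends on all its
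variables. The first consequence concerns secret sharing. A scheme for $f$ is
\emph{perfect} if every set of parties accepted by $f$ can recover the secret, while
the joint distribution of the shares of any other set does not depend on the secret.

\begin{corollary}[using \cite{BL88}]\label{cor:sharing}
For every nonconstant weighted threshold function of $n$ variables and every finite
abelian group $G$, there is a perfect secret sharing scheme for secrets in $G$ whose
shares consist of $n^{O(1)}$ elements of $G$ in total.
\end{corollary}

Theorem~\ref{thm:main} can also be applied to each gate of a larger circuit.

\begin{corollary}\label{cor:tc}
Suppose that $f\colon\IB^n\to\IB$ is computed in depth $d$ by $S$ gates, each of them
a weighted threshold function of arbitrary fan-in. Then $D_+(f)=O(d\log(n+S))$. In
particular, for constant $d$ and polynomial $S$, the function $f$ has a monotone
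formula of polynomial size.
\end{corollary}

\paragraph*{Derivatives in a protocol.}
The proof of Theorem~\ref{thm:ikl} splits an input into a stable base point and a
perturbation. The effect of the perturbation, called the \emph{hazard derivative}, is
pushed through the circuit by a chain rule. It depends monotonically on the
perturbation even if the base point is processed with negations. A similar notion
for integers appears inside our communication protocol.

One player's input serves as the base point, and the difference between the two
players' carries serves as the derivative. Suppose first that this difference is
nonnegative, as it is for the lowest and the highest resolution of a ternary input.
We show that the players can then find its most significant nonzero entry in
$O(\log n)$ rounds, sending only residues modulo $32$. For general inputs the
residues can be misleading, and checking each round separately would cost too much.
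A chain rule with constant slope combines all the checks into one linear inequality
with polynomially bounded weights. That inequality can be handled by \cite{AKS83}.

\paragraph*{Further results.}
The circuits of Theorem~\ref{thm:main} can be constructed from rational weights in
polynomial time (Appendix~\ref{app:explicit}), so the schemes of
Corollary~\ref{cor:sharing} are also computationally efficient. Finally, the theorem
has a counterpart for non-monotone functions.

\begin{theorem}\label{thm:adder}
For $n,N\ge2$, the binary representation of the sum of $n$ numbers of $N$ bits can be
computed by a hazard-free circuit of depth $O(\log(nN))$ and size $(nN)^{O(1)}$.
\end{theorem}

In Section~\ref{sec:adder} we use Theorem~\ref{thm:ikl} to derive each of
Theorems~\ref{thm:main} and~\ref{thm:adder} from the other. We have not optimized any
constants, and the exponents we obtain are far too large for practical use.

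\section{Related work}

The size of the weights is a classical subject. Integers of $O(n\log n)$ bits always
suffice \cite{Mur71}, and H\aa stad \cite{Has94} showed that this many bits can be
necessary. Goldmann, H\aa stad and Razborov \cite{GHR92} simulated a weighted
threshold gate by polynomially many majority gates in depth two, using negations.
Goldmann and Karpinski \cite{GK98} asked whether a constant-depth simulation can be
monotone. Hofmeister \cite{Hof92} had excluded this for depth two, and Chen, Oliveira
and Servedio \cite{COS17} excluded it for every constant depth. Thus large weights
do add power to shallow monotone circuits. Theorem~\ref{thm:main} shows that they add
none at logarithmic depth and fan-in two.

The closest earlier work is that of Beimel and Weinreb \cite{BW06}, whose circuits
have unbounded fan-in and logarithmic depth. Treating the weights column by column
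and encoding carries monotonically, as we do in Section~\ref{sec:circuits}, goes back
to their paper and is also used in \cite{COS17}.

Weighted secret sharing was already proposed by Shamir \cite{Sha79}, who gave each
party as many shares as its weight. This can be exponential in $n$. Besides their
quasipolynomial perfect schemes, Beimel and Weinreb obtained polynomial schemes that
are secure under computational assumptions. The weighted structures with ideal
schemes are characterized in \cite{BTW08}. More recent constructions save on share
size by allowing a gap between the privacy and reconstruction thresholds
\cite{BHS23,GJM23}, or by approximating the access structure \cite{FG24}.
Corollary~\ref{cor:sharing} needs none of these relaxations.

We work with the communication game of Karchmer and Wigderson \cite{KW90}, which was
extended to hazard-free formulas in \cite{IKS23}. Hazard-free circuits for
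finite-state transducers are studied in \cite{BLM22}. The search problem in
Section~\ref{sec:search} is an ordered variant of the fork game of Grigni and Sipser
\cite{GS95}. For the fork game with length $N$ and alphabet size $k$, they proved a
lower bound of $\Omega(\log N\log k)$. Our variant admits additional answers, and we
show that these bring the cost down to $O(\log N+\log k)$.

Three further ingredients have precedents. Querying a weighted quantile and then
reweighting is the standard strategy in noisy binary search \cite{BZ74,BOH08}.
Comparing counts through a few binary digits at a time occurs in the non-monotone
protocol of Brodal and Husfeldt \cite{BH96}. Using threshold circuits to turn a
discrepancy of the wrong sign into one of the right sign is the idea behind
Berkowitz's theorem on slice functions \cite{Ber82}. What is new here, to our
knowledge, is the search in Section~\ref{sec:search} and its verification by a chain
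rule.

\section{Definitions}

We write $[P]$ for the truth value of a statement $P$. All protocols are
deterministic. To \emph{find} an object means that it is determined by the messages
sent.

In the \emph{game} of a nonconstant monotone function $f$, Alice holds
$x\in f^{-1}(1)$ and Bob holds $y\in f^{-1}(0)$. They must find an index $i$ with
$x_i=1$ and $y_i=0$.

\begin{proposition}[\cite{KW90}]\label{prop:kw}
The least number of bits that suffices to solve the game of $f$ on all inputs equals
$D_+(f)$.
\end{proposition}

We recall one direction, because we use it as a subroutine. Given a monotone circuit
that accepts Alice's string and rejects Bob's, the players \emph{descend} it from the
output. At an $\OR$-gate Alice names a predecessor that is $1$ on her string, and at
an $\AND$-gate Bob names one that is $0$ on his. They arrive at a variable that is $1$
for Alice and $0$ for Bob.

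\begin{proposition}[\cite{AKS83}]\label{prop:aks}
For all $m\ge2$ and $v$, the function $[z_1+\dots+z_m\ge v]$ has a monotone circuit of
depth $O(\log m)$, which can be constructed in time polynomial in $m$.
\end{proposition}

A \emph{form} is a vector $\mu$ of nonnegative integers, regarded as the linear
function $\mu(v)=\sum_j\mu_jv_j$. We write $\one_{>p}$ for the form with coefficient
$1$ at the indices $j>p$ and $0$ elsewhere, and define $\one_{\ge p}$ likewise. The
players \emph{announce} a form when each of them sends its value on his or her own
vector.

\section{Derivatives of integer-valued functions}

\subsection{Counting unstable bits}

Let $x\le y$ be Boolean vectors. They are the lowest and the highest resolution of the
ternary string that has $\mfu$ wherever they differ. For a Boolean function $h$, the
hazard derivative $\diff h(x;y-x)$ of \cite{IKL19} is $1$ if $h$ is nonconstant on the
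resolutions of this string, and $0$ otherwise. If $g\colon\IB^n\to\IZ$ is monotone and
$g_r=[g\ge r]$, then $\diff g_r(x;y-x)=1$ precisely when $g(x)<r\le g(y)$. Hence
\[
  g(y)-g(x)=\sum_r \diff g_r(x;y-x).
\]
So the difference counts the unstable bits in the unary encoding of $g$.

Accordingly, when Alice holds an integer vector $a$ and Bob holds $b$, we call
$e=b-a$ the \emph{derivative}. Neither player knows it. Derivatives that come from a
ternary input are nonnegative, and so is every form evaluated on them. The next lemma
says that a form with a negative value can be traced back cheaply to a negative entry.

\subsection{Tracing a negative derivative}

\begin{lemma}\label{lem:trace}
Let Alice and Bob hold integer vectors $\alpha$ and $\beta$ with entries in $[-K,K]$.
Let $\mu$ be a form known to both, with coefficient sum $\Lambda$, such that
$\mu(\beta-\alpha)<0$. Then they can find $j$ and $r$ with $\alpha_j\ge r>\beta_j$ using
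$O(\log(2K\Lambda))$ bits.
\end{lemma}
\begin{proof}
The players announce $\mu$. Alice writes down the bit $[\alpha_j\ge r]$, repeated
$\mu_j$ times, for every $j$ and every integer $r$ with $-K<r\le K$. Her string has
length $2K\Lambda$ and contains $v=\mu(\alpha)+K\Lambda$ ones. Bob does the same with
$\beta$, and his string contains fewer than $v$ ones. They descend the circuit of
Proposition~\ref{prop:aks} for the threshold $v$. The position they reach belongs to a
pair $(j,r)$ as required.
\end{proof}

\subsection{The chain rule}

Suppose that each step of a process multiplies the derivative by at most $8$. Then a
derivative that starts at zero never becomes positive. If it does become positive, the
players can find an offending step for about the price of sending one number.

\begin{lemma}[Chain rule]\label{lem:chain}
Let Alice hold integers $\alpha_0,\dots,\alpha_T$ and Bob hold
$\beta_0,\dots,\beta_T$, all in $[-K,K]$, with $\alpha_0=\beta_0=0$. Put
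$\zeta_t=\beta_t-\alpha_t$ and suppose that $\zeta_T>0$. Then they can find $t<T$ with
$\zeta_{t+1}>8\zeta_t$ using $O(T+\log K)$ bits.
\end{lemma}
\begin{proof}
We have
\[
  \sum_{t=0}^{T-1}8^{T-1-t}\,(8\zeta_t-\zeta_{t+1})=8^T\zeta_0-\zeta_T<0 .
\]
Apply Lemma~\ref{lem:trace} to Alice's numbers $8\alpha_t-\alpha_{t+1}$, Bob's numbers
$8\beta_t-\beta_{t+1}$, and the form with coefficients $8^{T-1-t}$. The numbers lie in
$[-9K,9K]$, and the coefficient sum is less than $8^T$.
\end{proof}

\section{Locating the most significant unstable digit}\label{sec:search}

This section contains the core of the proof.

\begin{theorem}\label{thm:search}
Let $k,N\ge2$. Alice holds $a=(a_0,\dots,a_N)$ and Bob holds $b=(b_0,\dots,b_N)$, with
entries in $\{0,\dots,k\}$. Suppose that $e=b-a$ satisfies $e_0>0\ge e_N$. Using
$O(\log(kN))$ bits, they can find one of the following:
\begin{enumerate}
\item[\textup{(i)}] an index $j$ and an integer $r$ with $a_j\ge r>b_j$;
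\item[\textup{(ii)}] an index $p<N$ with $e_p>0\ge e_{p+1}$, together with
$a_p,a_{p+1},b_p,b_{p+1}$.
\end{enumerate}
\end{theorem}

Binary search would take $\log N$ comparisons of $\log k$ bits each. We instead
maintain a form $\lambda$ and a scale $H$, and we aim to keep $\lambda(e)<H$. If $e$ is
nonnegative, this inequality forces $e_j=0$ as soon as $\lambda_j\ge H$. It also
confines every partial sum of $\lambda(e)$ to $[0,H)$, so a few bits suffice to
estimate such a sum. This reasoning only motivates the protocol. None of the proofs
below assumes that $e$ is nonnegative.

\subsection{The search}\label{sec:loop}

The players keep a common state consisting of an index $p$, a scale $H$, a form
$\lambda$ with positive coefficients, and a \emph{witness} form $\rho^*$. Initially
\[
  p=0,\qquad H=H_0:=16(N+1)k,\qquad \lambda=(1,\dots,1),\qquad \rho^*=(1,0,\dots,0).
\]
The \emph{potential} of a state is $\Phi=\sum_{j>p}H/\lambda_j$. While $\Phi>1$, the
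players perform the following round.

\begin{enumerate}
\item Let $q>p$ be the least index with $\sum_{p<j\le q}H/\lambda_j\ge\Phi/4$. Let $\rho$
be the form with $\rho_j=\lambda_j$ for $j\ge q$ and $\rho_j=0$ for $j<q$.
\item Alice sends $\lfloor16\rho(a)/H\rfloor\bmod32$ and Bob sends
$\lfloor16\rho(b)/H\rfloor\bmod32$.
\item If the two residues differ, they set $p\gets q$ and $\rho^*\gets\rho$.
\item If the two residues agree, they set $\lambda\gets\lambda+7\rho$ and $H\gets2H$.
\end{enumerate}

Let $T$ be the number of rounds in which the residues agree, and number these rounds
$t=0,\dots,T-1$. Write $\lambda^t$, $\rho^t$ and $H_t$ for the values of $\lambda$,
$\rho$ and $H$ used in round $t$, and $\lambda^T$, $H_T$ for the final values. Thus
\begin{equation}\label{eq:update}
  \lambda^{t+1}=\lambda^t+7\rho^t,\qquad H_{t+1}=2H_t .
\end{equation}
Both $\rho^t$ and $\lambda^t-\rho^t$ are forms, and all coefficients of $\lambda^t$ are
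at most $8^t$.

\begin{lemma}\label{lem:loop}
The search stops after $O(\log(kN))$ rounds. In its final state:
\begin{enumerate}
\item[\textup{(a)}] $\lambda^T_j\ge H_T$ for all $j>p$;
\item[\textup{(b)}] $\rho^*(e)\ne0$, and the coefficients of $\rho^*$ are at most $8^T$
and vanish for $j<p$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the residues differ, the terms with $p<j\le q$ leave the potential, so it drops to
at most $3\Phi/4$. Suppose that they agree, and let $\Phi'=\sum_{p<j<q}H/\lambda_j$. By
the choice of $q$ we have $\Phi'<\Phi/4$. The terms with $p<j<q$ are doubled and the
terms with $j\ge q$ are divided by $4$. The new potential is therefore
\[
  2\Phi'+\tfrac14(\Phi-\Phi')<\tfrac{11}{16}\Phi .
\]
The initial potential is $NH_0$, which gives the bound on the number of rounds. At the
end $\Phi\le1$, which gives (a).

Statement (b) holds initially because $e_0>0$. Afterwards $p$ and $\rho^*$ change only
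together, in rounds where the residues differ. In such a round $\rho(a)\ne\rho(b)$, and
$\rho$ vanishes below the new value of $p$.
\end{proof}

In particular $8^T$ and $H_T$ are $(kN)^{O(1)}$. So for each form used below,
announcing it or applying Lemma~\ref{lem:trace} to it costs $O(\log(kN))$ bits.

\subsection{Rounding the derivative}

The values $\lambda^t(e)$ are meant to be small, but they need not be zero, and the
chain rule would amplify them. We therefore round them first. To keep her own value
away from the upper end of a rounding interval, Alice sends the two-bit offsets
\[
  o_t=\lfloor4\lambda^t(a)/H_t\rfloor\bmod4\qquad(t=1,\dots,T).
\]
Put $o_0=0$, which agrees with this formula because $\lambda^0(a)\le H_0/16$. For
$v\in\{a,b\}$ define
\[
  g_t(v)=\Bigl\lfloor\frac{\lambda^t(v)-o_tH_t/4}{H_t}\Bigr\rfloor,
  \qquad\text{and let}\qquad \zeta_t=g_t(b)-g_t(a).
\]
Alice knows $g_t(a)$ and Bob knows $g_t(b)$. These integers are $(kN)^{O(1)}$ in
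absolute value, and $g_0(a)=g_0(b)=0$. By the choice of $o_t$, we can write
$\lambda^t(a)-o_tH_t/4=H_t\,g_t(a)+\delta_t$ with $0\le\delta_t<H_t/4$. Consequently
\begin{equation}\label{eq:zeta}
  \zeta_t=\Bigl\lfloor\frac{\lambda^t(e)+\delta_t}{H_t}\Bigr\rfloor,
  \qquad\text{and so}\qquad \lambda^t(e)<(\zeta_t+1)H_t .
\end{equation}

\begin{lemma}\label{lem:slope}
Let $t<T$. If $\rho^t(e)\ge0$ and $(\lambda^t-\rho^t)(e)\ge0$, then
$\zeta_{t+1}\le8\zeta_t$.
\end{lemma}
\begin{proof}
Write $Z=\lambda^t(e)$ and $R=\rho^t(e)$. Then $0\le R\le Z$, and
$\lambda^{t+1}(e)=Z+7R$ by \eqref{eq:update}. Since $Z\ge0$, equation~\eqref{eq:zeta}
gives $\zeta_t\ge0$.

Suppose that $\zeta_t=0$. Then $0\le R\le Z<H_t$, so
\[
  0\le\lfloor16\rho^t(b)/H_t\rfloor-\lfloor16\rho^t(a)/H_t\rfloor\le16 .
\]
The two integer parts are congruent modulo $32$, because the residues agreed in round
$t$. Hence they are equal, and $R<H_t/16$. It follows that
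\[
  \lambda^{t+1}(e)+\delta_{t+1}<\tfrac{23}{16}H_t+\tfrac14H_{t+1}
  =\tfrac{31}{32}H_{t+1},
\]
and so $\zeta_{t+1}\le0$.

Now suppose that $\zeta_t\ge1$. Then $Z<(\zeta_t+1)H_t\le\zeta_tH_{t+1}$, so
\[
  \lambda^{t+1}(e)+\delta_{t+1}\le8Z+\delta_{t+1}<\bigl(8\zeta_t+\tfrac14\bigr)H_{t+1},
\]
and so $\zeta_{t+1}\le8\zeta_t$.
\end{proof}

\subsection{Checking the search}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
The players run the search, Alice sends the offsets, and they announce $\lambda^T$.
Both now know $\zeta_T$.

\emph{Case 1: $\zeta_T>0$.} They apply Lemma~\ref{lem:chain} to the sequences $g_t(a)$
and $g_t(b)$, and find $t$ with $\zeta_{t+1}>8\zeta_t$. They announce $\lambda^t$ and
$\rho^t$. By Lemma~\ref{lem:slope}, one of the forms $\rho^t$ and $\lambda^t-\rho^t$ is
negative on $e$, and they can see which. Lemma~\ref{lem:trace} then yields an answer of
type~(i).

\emph{Case 2: $\zeta_T\le0$.} By \eqref{eq:zeta} we have $\lambda^T(e)<H_T$. The players
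announce $\rho^*$, $\one_{\ge p}$, $\one_{>p}$ and $\one_{>p+1}$. This reveals $a_p$ and
$b_p$, and also $a_{p+1}$ and $b_{p+1}$ if $p<N$. It further reveals the values of
\[
  \lambda^T-H_T\one_{>p},\qquad \rho^*,\qquad 8^T\one_{\ge p}-\rho^*,\qquad \one_{>p+1}.
\]
By Lemma~\ref{lem:loop}, all four have nonnegative coefficients. If one of them is
negative on $e$, Lemma~\ref{lem:trace} yields an answer of type~(i).

Assume that all four are nonnegative on $e$, and put $\sigma=\one_{>p}(e)$. The first
form gives $H_T\sigma\le\lambda^T(e)<H_T$. As $\sigma$ is an integer, $\sigma\le0$. The
second form, together with $\rho^*(e)\ne0$, gives $\rho^*(e)>0$. The third then gives
$e_p+\sigma>0$, so $e_p>0$. Since $e_N\le0$, we have $p<N$. Finally, the fourth form
gives $e_{p+1}=\sigma-\one_{>p+1}(e)\le0$. This is an answer of type~(ii).

The search costs ten bits per round, and the offsets cost $2T$ bits. What follows is a
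constant number of announcements and at most one use each of Lemmas~\ref{lem:chain}
and~\ref{lem:trace}. The total is $O(\log(kN))$.
\end{proof}

\section{Constructing the monotone circuits}\label{sec:circuits}

Let $f$ be a nonconstant weighted threshold function of $n\ge2$ variables. By
\cite{Mur71}, we may assume that the weights and the threshold are integers with
\[
  w_1,\dots,w_n\ge0,\qquad \sum_{i=1}^n w_i<2^N,\qquad 1\le\theta\le2^N,
  \qquad 2\le N=O(n\log n).
\]
Put $w_0=2^N-\theta$, and extend each $z\in\IB^n$ by $z_0=1$. For $0\le j\le N$ define
\[
  s_j(z)=\sum_{i=0}^n z_i\,\frac{w_i\bmod2^j}{2^j},\qquad c_j(z)=\lfloor s_j(z)\rfloor .
\]
Thus $c_j(z)\in\{0,\dots,n\}$ is the carry into column $j$ when the selected weights are
added. We have $c_0(z)=0$, and $c_N(z)\ge1$ if and only if $f(z)=1$. Let $\col_j(z)$ be
the number of indices $i\ge0$ such that $z_i=1$ and the digit of $2^j$ in $w_i$ is $1$.
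Then $s_{j+1}=(s_j+\col_j)/2$, and hence
\begin{equation}\label{eq:carry}
  c_{j+1}(z)=\bigl\lfloor(c_j(z)+\col_j(z))/2\bigr\rfloor\qquad(0\le j<N).
\end{equation}

Two statements about carries can be tested with small weights.

\begin{lemma}\label{lem:local}
For all $j$ and all integers $r,r'$ there are monotone circuits of depth $O(\log n)$
with the following behavior.
\begin{enumerate}
\item[\textup{(i)}] The first accepts $z$ if $c_j(z)\ge r$, and rejects $z$ if
$c_j(z)\le r-2$.
\item[\textup{(ii)}] The second, for $j<N$, accepts $z$ if $c_j(z)\le r$ and
$c_{j+1}(z)\ge r'$. It rejects $z$ if $c_j(z)\ge r$ and $c_{j+1}(z)<r'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $\varphi_i=(w_i\bmod2^j)/2^j$ and
$h(z)=n\varphi_0+\sum_{i=1}^n\lfloor n\varphi_i\rfloor z_i$. Then
$n s_j(z)-n\le h(z)\le n s_j(z)$. We test whether $h(z)\ge n(r-1)$. If $c_j(z)\ge r$, then
$s_j(z)\ge r$ and the test succeeds. If $c_j(z)\le r-2$, then $s_j(z)<r-1$ and the test
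fails.

For (ii), we test whether $\col_j(z)\ge2r'-r$. By \eqref{eq:carry}, the condition
$c_{j+1}(z)\ge r'$ is equivalent to $\col_j(z)\ge2r'-c_j(z)$. Both claims follow.

In each test the weights of the variables are nonnegative integers with sum at most
$n^2$. So Proposition~\ref{prop:aks} applies after repeating variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Constant functions are trivial, so let $f$ be as above. We solve its game. Given
$x\in f^{-1}(1)$ and $y\in f^{-1}(0)$, the players put
\[
  a_j=c_j(x),\qquad b_j=c_j(y)+1\qquad(0\le j\le N).
\]
These numbers lie in $\{0,\dots,n+1\}$, and
\begin{equation}\label{eq:boundary}
  a_0=0,\qquad a_N\ge1,\qquad b_0=b_N=1 .
\end{equation}
So Theorem~\ref{thm:search} applies with $k=n+1$, at a cost of $O(\log n)$ bits.

An answer of type (i) gives $j$ and $r$ with $c_j(x)\ge r$ and $c_j(y)\le r-2$. Then the
first circuit of Lemma~\ref{lem:local} accepts $x$ and rejects $y$.

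An answer of type (ii) gives $p$ with $c_p(x)\le c_p(y)$ and $c_{p+1}(x)>c_{p+1}(y)$.
Then the second circuit of Lemma~\ref{lem:local}, for $j=p$, $r=a_p$ and $r'=a_{p+1}$,
accepts $x$ and rejects $y$.

In both cases the players know the circuit. They descend it with $O(\log n)$ further
bits and reach an index $i$ with $x_i=1$ and $y_i=0$. Proposition~\ref{prop:kw}
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharing}]
Take a monotone formula of polynomial size for $f$, eliminate its constants, and apply
the construction of Benaloh and Leichter \cite{BL88}. The secret is placed at the
root. An $\OR$-gate passes its value to both children. An $\AND$-gate splits its value
into two uniformly random summands in $G$, one for each child. Party $i$ receives the
values at the leaves labeled $x_i$. By \cite{BL88} this scheme is perfect, and it uses
one group element per leaf.
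\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tc}]
After parallel wires are merged, each gate has at most $n+S$ inputs. Replace each gate
by the circuit from Theorem~\ref{thm:main}.
\end{proof}

\section{Hazard-free addition}\label{sec:adder}

We now return to ternary inputs. The parity of a carry is not monotone, but it can be
read from the unary encoding of the carry without creating a hazard.

\begin{proof}[Proof of Theorem~\ref{thm:adder}]
Let $X_{i,l}$ be the digit of $2^l$ in the $i$th summand, with $X_{i,l}=0$ for $l\ge N$.
The carry into column $j$ is
\[
  c_j=\Bigl\lfloor2^{-j}\sum_{i=1}^n\sum_{l<j}2^lX_{i,l}\Bigr\rfloor\in\{0,\dots,n-1\}.
\]
Digit $j$ of the sum is the parity of the bits $X_{1,j},\dots,X_{n,j}$ and
$[c_j\ge1],\dots,[c_j\ge n-1]$. Each $[c_j\ge v]$ is a weighted threshold function of at
most $nN$ variables. We compute these functions by Theorem~\ref{thm:main}, and the
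parity by a balanced tree of constant-size $\XOR$ circuits. The depth is
$O(\log(nN))$, and the size is polynomial.

Suppose that output $j$ is $\mfu$ on some ternary input. Then some input of the parity
tree is $\mfu$. We show that digit $j$ differs on two resolutions.

If some $X_{i,j}$ is $\mfu$, then flipping it in any resolution flips digit $j$.
Otherwise column $j$ is stable, and the circuit for some $[c_j\ge v]$ outputs $\mfu$.
That circuit is monotone, and so it is hazard-free by Theorem~\ref{thm:ikl}. Hence $c_j$
is larger on the highest resolution than on the lowest. Pass from the lowest to the
highest by raising one bit at a time. Each step increases $c_j$ by at most one, so some
step increases it by exactly one. That step flips digit $j$.
\end{proof}

The hazard derivative gives the converse implication.

\begin{proposition}
Suppose that the sum of $n+1$ numbers of $N$ bits has a hazard-free circuit of depth
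$d$. Then $D_+(f)\le d$ for every $f$ represented as in Section~\ref{sec:circuits}.
\end{proposition}
\begin{proof}
Feed the numbers $w_0,w_1x_1,\dots,w_nx_n$ into the adder, so that each input digit is a
constant or a variable $x_i$. Even if the digits wired to variables are set
independently, the sum stays below $2^{N+1}$. On all such settings, output digit $N$
therefore indicates whether the sum reaches $2^N$, which is a monotone condition. In
particular this digit computes $f$.

Suppose that $f$ has the same value on the lowest and the highest resolution of a
ternary input. By monotonicity, digit $N$ has this value on every resolution of the
adder's input digits, so the adder outputs it. We have thus obtained a hazard-free
circuit for $f$, and Theorem~\ref{thm:ikl} applies.
\end{proof}

\section{Future directions}

A run of our protocol descends up to three sorting networks in succession, so the
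exponent in Theorem~\ref{thm:main} is very large. It would be interesting to know whether
weights cost anything in the exponent. Is some weighted threshold function
polynomially harder for monotone formulas than majority? For secret sharing, linear
algebra can replace sorting networks, and much smaller schemes may exist. Can the
total share size be made nearly quadratic in $n$, or even nearly linear?

The chain rule also suggests a general method. One first designs a protocol for pairs
of inputs whose derivative is nonnegative, and then removes this assumption by bounding
the slope of each round. We do not know for which other monotone functions with shallow
non-monotone circuits this method succeeds.

\appendix
\section{Building the circuits in polynomial time}\label{app:explicit}

Proposition~\ref{prop:kw} does not by itself give an efficient construction, because it
does not say how to label leaves that no pair of inputs reaches. For our protocol this
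can be done.

\begin{proposition}
Given rational weights and a rational threshold, a circuit as in
Theorem~\ref{thm:main} can be constructed in polynomial time.
\end{proposition}
\begin{proof}
Frank and Tardos \cite{FT87} give a polynomial-time algorithm that replaces a vector in
$\mathbb{Q}^{n+1}$ by an integer vector with $O(n^3)$ bits per entry, preserving the
sign of its inner product with every vector in $\{-1,0,1\}^{n+1}$. Apply it to
$(w_1,\dots,w_n,\theta)$. This preserves $f$ and the signs of the weights, and allows us
to take $N=O(n^3)$. The protocol tree still has depth $O(\log n)$. The common state at
each node can be computed in polynomial time from the messages leading to it.

Say that $x\in f^{-1}(1)$ \emph{fits} a node if each of Alice's messages on the path to
the node is the one she would send on input $x$ after the preceding messages. Define
this for $y\in f^{-1}(0)$ in the same way, using Bob's messages. Place $\OR$-gates at
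Alice's nodes and $\AND$-gates at Bob's. Suppose that each leaf carries a circuit that
accepts every $x$ that fits it and rejects every $y$ that fits it. By induction the same
holds at every node, so the root computes $f$. We may cut the tree and place the
constant $0$ at any node that no $x$ fits, and the constant $1$ at any node that no $y$
fits.

In each use of Lemma~\ref{lem:trace}, the two values of $\mu$ are determined by earlier
announcements, so we omit its first message pair. If Alice's value exceeds Bob's, the
descent ends at a pair $(j,r)$ such that $\alpha_j\ge r$ for every $x$ that fits and
$\beta_j<r$ for every $y$ that fits. Lemma~\ref{lem:local} likewise makes one statement
about accepted inputs and a separate one about rejected inputs. We can therefore attach
its circuits as soon as an answer of type (i) or (ii) is reached.

It remains to treat the three places where the protocol draws a conclusion from
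announced numbers. At each of them we perform checks that concern one player at a time.
A failed check shows that no input of that player fits, and we cut the tree.
\begin{enumerate}
\item After $\lambda^T$ is announced, we check that both values lie in
$[0,8^T(N+1)k]$ and that Alice's value reproduces $o_T$. If the resulting $\zeta_T$ is
positive, then $T\ge1$, and the two values needed in Lemma~\ref{lem:chain} are $-g_T(a)$
and $-g_T(b)$, in the required order. Otherwise the announced values satisfy
$\lambda^T(e)<H_T$.
\item In Case 1, after $\lambda^t$ and $\rho^t$ are announced, we check that each
player's values reproduce that player's residue in round $t$. We check that they satisfy
the inequality obtained for that player from Lemma~\ref{lem:trace} inside
Lemma~\ref{lem:chain}. We also check that Alice's values reproduce $o_t$ and $o_{t+1}$.
The proof of Lemma~\ref{lem:slope} uses nothing else, so one of the two forms is negative
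on the announced values.
\item In Case 2, if $p>0$, we check that each player's value of $\rho^*$ reproduces that
player's residue in the round that set $\rho^*$. If $p=0$, we check that these values are
$0$ for Alice and $1$ for Bob. If $p=N$, we check the revealed entries $a_N$ and $b_N$
against \eqref{eq:boundary}. The argument of Case 2 then applies to the announced values,
and gives a negative form or an answer of type (ii).
\end{enumerate}
All checks take polynomial time, and the tree has polynomial size.
\end{proof}

\begin{thebibliography}{GJM{\etalchar{+}}23}
\small

\bibitem[AKS83]{AKS83} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Sorting in $c\log n$
parallel steps. \emph{Combinatorica}, 3(1):1--19, 1983.

\bibitem[Ber82]{Ber82} S.~Berkowitz. On some relationships between monotone and
non-monotone circuit complexity. Technical report, University of Toronto, 1982.

\bibitem[BH96]{BH96} G.~S. Brodal and T.~Husfeldt. A communication complexity proof that
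symmetric functions have logarithmic depth. BRICS Report RS-96-1, 1996.

\bibitem[BHS23]{BHS23} F.~Benhamouda, S.~Halevi, and L.~Stambler. Weighted secret sharing
from wiretap channels. In \emph{ITC}, 2023.

\bibitem[BL88]{BL88} J.~Benaloh and J.~Leichter. Generalized secret sharing and monotone
functions. In \emph{CRYPTO}, 1988.

\bibitem[BLM22]{BLM22} J.~Bund, C.~Lenzen, and M.~Medina. Small hazard-free transducers.
In \emph{ITCS}, 2022.

\bibitem[BOH08]{BOH08} M.~Ben-Or and A.~Hassidim. The Bayesian learner is optimal for
noisy binary search (and pretty good for quantum as well). In \emph{FOCS}, 2008.

\bibitem[BTW08]{BTW08} A.~Beimel, T.~Tassa, and E.~Weinreb. Characterizing ideal weighted
threshold secret sharing. \emph{SIAM J. Discrete Math.}, 22(1):360--397, 2008.

\bibitem[BW06]{BW06} A.~Beimel and E.~Weinreb. Monotone circuits for monotone weighted
threshold functions. \emph{Inform. Process. Lett.}, 97(1):12--18, 2006.

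\bibitem[BZ74]{BZ74} M.~V. Burnashev and K.~Sh. Zigangirov. An interval estimation problem
for controlled observations. \emph{Problems of Information Transmission}, 10(3), 1974.

\bibitem[COS17]{COS17} X.~Chen, I.~C. Oliveira, and R.~A. Servedio. Addition is
exponentially harder than counting for shallow monotone circuits. In \emph{STOC}, 2017.

\bibitem[FG24]{FG24} O.~Farr\`as and M.~Guiot. Reducing the share size of weighted
threshold secret sharing schemes via Chow parameters approximation. In \emph{TCC}, 2024.

\bibitem[FT87]{FT87} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine
approximation in combinatorial optimization. \emph{Combinatorica}, 7(1):49--65, 1987.

\bibitem[GHR92]{GHR92} M.~Goldmann, J.~H\aa stad, and A.~Razborov. Majority gates vs.\
general weighted threshold gates. \emph{Comput. Complexity}, 2:277--300, 1992.

\bibitem[GJM$^+$23]{GJM23} S.~Garg, A.~Jain, P.~Mukherjee, R.~Sinha, M.~Wang, and
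Y.~Zhang. Cryptography with weights: MPC, encryption and signatures. In \emph{CRYPTO},
2023.

\bibitem[GK98]{GK98} M.~Goldmann and M.~Karpinski. Simulating threshold circuits by
majority circuits. \emph{SIAM J. Comput.}, 27(1):230--246, 1998.

\bibitem[GS95]{GS95} M.~Grigni and M.~Sipser. Monotone separation of logarithmic space
from logarithmic depth. \emph{J. Comput. System Sci.}, 50(3):433--437, 1995.

\bibitem[H\aa s94]{Has94} J.~H\aa stad. On the size of weights for threshold gates.
\emph{SIAM J. Discrete Math.}, 7(3):484--492, 1994.

\bibitem[Hof92]{Hof92} T.~Hofmeister. The power of negative thinking in constructing
threshold circuits for addition. In \emph{Structure in Complexity Theory}, 1992.

\bibitem[IKL$^+$19]{IKL19} C.~Ikenmeyer, B.~Komarath, C.~Lenzen, V.~Lysikov, A.~Mokhov,
and K.~Sreenivasaiah. On the complexity of hazard-free circuits. \emph{J. ACM}, 66(4),
2019.

\bibitem[IKS23]{IKS23} C.~Ikenmeyer, B.~Komarath, and N.~Saurabh. Karchmer--Wigderson
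games for hazard-free computation. In \emph{ITCS}, 2023.

\bibitem[KW90]{KW90} M.~Karchmer and A.~Wigderson. Monotone circuits for connectivity
require super-logarithmic depth. \emph{SIAM J. Discrete Math.}, 3(2):255--265, 1990.

\bibitem[Mur71]{Mur71} S.~Muroga. \emph{Threshold Logic and Its Applications}. Wiley,
1971.

\bibitem[Sha79]{Sha79} A.~Shamir. How to share a secret. \emph{Comm. ACM},
22(11):612--613, 1979.

\bibitem[Val84]{Val84} L.~G. Valiant. Short monotone formulae for the majority function.
\emph{J. Algorithms}, 5(3):363--366, 1984.

\end{thebibliography}

\end{document}
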